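\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ce}{\check e}
\newcommand{\hc}{\check h}
\newcommand{\cG}{\check G}
\newcommand{\sV}{\mathsf V}
\newcommand{\bK}{\mathbf K}
\newcommand{\bk}{\mathbf k}
\newcommand{\bff}{\mathbf f}
\newcommand{\st}{\mathsf t}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\alt}{\operatorname{alt}}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{pro}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Effective central charges of $\cW$-algebras and affine cells}
\author{Claude}
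\date{Autonomous unpublished manuscript}

\begin{abstract}
The effective central charge of a $\cW$-algebra has been known at admissible levels and in scattered further examples. We compute it for the Drinfeld--Sokolov reductions of simple affine vertex algebras, in every type, for every nilpotent element, and at every noncritical level. The answer is expressed through Lusztig's bijection between affine cells and nilpotent orbits. The proof varies the level while holding the Coxeter combinatorics fixed, which assembles characters into a positive heat semigroup.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The size of a module $M$ over a vertex algebra is read from its character at high temperature. Following Kac--Wakimoto \cite{KW88}, we say that $M$ has \emph{weight} $\mathbf w$ and \emph{growth} $\mathbf g$ if, for some $a>0$,
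\begin{equation}\label{e:asy}
\tr_M e^{-\beta L_0}\sim a\,\beta^{\mathbf w/2}\exp\Big(\frac{\pi^2\mathbf g}{6\beta}\Big)\qquad\text{as }\beta\downarrow0 .
\end{equation}
The growth is also called the \emph{effective central charge}. It counts degrees of freedom, as Gelfand--Kirillov dimension does for enveloping algebras. It is the main tool for detecting isomorphisms between $\cW$-algebras in \cite{AEM}. For vertex algebras coming from four-dimensional theories, it is expected to recover the difference of the two conformal anomalies \cite{BR}.

\subsection{}
Let $\fg$ be a simple Lie algebra, $k$ a level, and $\kappa=k+h^\vee$. Let $L_\kappa(\lambda)$ be the simple $\widehat\fg$-module of level $k$ with highest weight $\lambda$, so that $L_\kappa(0)$ is the simple affine vertex algebra. For a nilpotent $f\in\fg$, let $H_f$ be quantum Drinfeld--Sokolov reduction. We include $f=0$, where $H_f$ is the identity.

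\medskip
\noindent{\bf Problem.} \emph{Determine the weight and growth of $H_f(L_\kappa(0))$, and more generally of $H_f(L_\kappa(\lambda))$ for dominant integral $\lambda$, at non-admissible levels.}
\medskip

At admissible levels the characters are modular functions, and one applies $\tau\mapsto-1/\tau$. At other levels they need not be modular. They are infinite alternating sums of inverse Kazhdan--Lusztig polynomials, in which the cancellation is exponentially large.

\subsection{}
For $\kappa\notin\mathbb Q_{\geq0}$ the vacuum module is simple \cite{GK}, and \eqref{e:Pi} below gives $(\mathbf w,\mathbf g)=(\dim\fg,\dim\fg^f)$ for its reduction. So let $\kappa\in\mathbb Q_{>0}$.

The integral Weyl group $W$ is then an affine Weyl group, and $L_\kappa(\lambda)$ is labelled by an element $u\in W$. Lusztig attaches to the two-sided cell of $u$ a nilpotent element $\ce$ in the Lie algebra of a dual group $\cG$. Let $\hc$ be the neutral element of an $\mathfrak{sl}_2$-triple through $\ce$. Normalizations are fixed in Section \ref{s:prelim}.

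\begin{theo}\label{t:main}
Let $\kappa\in\mathbb Q_{>0}$, let $\lambda$ be dominant integral, and let $f\in\fg$ be nilpotent. If $H_f(L_\kappa(\lambda))\neq0$, then it has weight and growth
\[
\mathbf w=\dim Z_{\cG}(\ce,\hc),\qquad \mathbf g=\dim\fg^f-\frac{3|\hc|^2}{\kappa}.
\]
For $\lambda=0$, the cell in question is that of the longest element of the stabilizer in $W$ of a point $y$, namely the point of the closed fundamental alcove conjugate to $\rho/\kappa$.
\end{theo}

Thus reduction preserves the weight and lowers the growth by the dimension of the orbit of $f$. The weight vanishes exactly when $\ce$ is distinguished.

\begin{cor}\label{c:A}
Let $\fg=\mathfrak{sl}_n$ and $\kappa=p/q>0$ in lowest terms. Write $n=mp+b$ with $0\leq b<p$. If $H_f(L_\kappa(0))\ne0$, then
\[
\mathbf g=\dim\fg^f-\frac{m(p^3-p)+b^3-b}{pq},\qquad
\mathbf w=\begin{cases}m^2&b>0,\\ m^2-1&b=0.\end{cases}
\]
\end{cor}

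Appendix \ref{a:gen} gives the same formulas for all simple highest weight modules over $\widehat\fg$ and over its principal $\cW$-algebra. It follows that the only modular invariant simple highest weight modules of the $\cW_n$-algebra at noncritical level are the minimal series. For $n=2$ this is a theorem of \cite{KW88}.

\subsection{Related works}

\subsubsection{}
The asymptotics of integrable characters are due to Kac--Peterson \cite{KP}. Kac--Wakimoto \cite{KW88} treated admissible modules, and conjectured that asymptotics of the shape \eqref{e:asy} hold very generally. For $\cW$-algebras at admissible level, see \cite{FKW} and Arakawa--van Ekeren--Moreau \cite{AEM}. These results are the case of Theorem \ref{t:main} in which $\ce$ is regular.

\subsubsection{}
Beyond admissible weights, closed character formulas were found for the Deligne series by Arakawa--Kawasetsu \cite{AK}, at certain negative integer levels by Kac--Wakimoto \cite{KW18}, and for the subregular cell by Bezrukavnikov--Kac--Krylov \cite{BKaK}. For modular properties in the quasi-lisse case, see \cite{AK,AEL}. We know of no earlier formula for $\mathbf w$ or $\mathbf g$ covering all cells.

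\subsubsection{}
Shan--Yan--Zhao \cite{SYZ1,SYZ2} proposed that affine cells govern the representation theory and associated varieties of simple affine vertex algebras. The cell in the last sentence of Theorem \ref{t:main} is the one they single out. See also \cite{Xie} for non-admissible $\cW$-algebras from the viewpoint of physics.

\subsection{The role of this paper}
Our contribution is the value of $\mathbf w$ and $\mathbf g$. The existence of the asymptotics is not assumed, and comes out of the same argument. We do not give the constant $a$ in closed form, and we do not treat the critical level.

The vertex algebra $H_f(L_\kappa(0))$ is nonzero exactly when $f$ lies in the associated variety of $L_\kappa(0)$ \cite{Ar15}. It was conjectured in \cite{KRW} to be the simple $\cW$-algebra in that case. We neither use nor prove this.

\subsection{Methods}
We start from the idea by which Campbell--Dhillon--Raskin \cite{CDR} proved the fundamental local equivalence. By Soergel \cite{So} and Fiebig \cite{Fi}, a block of category $\mathcal O$ depends only on a Coxeter group and a stabilizer. One may therefore translate the level by an integer to put more weights in the alcove, or pass to a Langlands dual algebra with the same integral Weyl group. We need this principle only for characters, where it is contained in a theorem of Kashiwara--Tanisaki \cite{KT}.

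We use all these translates at once. Their highest weights are dense in the alcove, and their characters are the Kazhdan--Lusztig coefficients of a single heat kernel with values in the group algebra of $W$. Since characters are positive, this heat semigroup is positive. Perron--Frobenius theory then replaces modular invariance.

The perturbation argument in Section \ref{ss:long} is the Nagaev--Guivarc'h method for local limit theorems \cite{HH}. Perron--Frobenius theory was applied to cells of finite-dimensional algebras in \cite{KM}.

\subsection{Comparison}
In finite type, the Gelfand--Kirillov dimension of a simple highest weight module is determined by its cell, by work of Joseph \cite{Jo} and Lusztig. The invariant there is the $a$-function, which for affine cells is the dimension of the Springer fiber of $\ce$. In Theorem \ref{t:main} a different invariant appears, the length of $\hc$. It enters through Kempf's theory of optimal cocharacters.

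\section{Preliminary material}\label{s:prelim}

This section fixes notation and states the results that we quote.

\subsection{Weyl groups}
Let $r$ be the rank of $\fg$, let $W_f$ be its Weyl group, and let $P$ be its weight lattice. We identify the real Cartan subalgebra $\sV$ with its dual by the invariant form for which long roots have square length $2$.

Write $\kappa=p/q>0$ in lowest terms. For a root $\alpha$ put $q_\alpha=q/\gcd(q,2/|\alpha|^2)$. Let $W$ be generated by the reflections of $\sV$ in the walls $(\alpha|x)\in q_\alpha\mathbb Z$. This is the integral Weyl group of every $\lambda\in P$ at level $k$. It preserves $\kappa^{-1}P$, and \emph{it depends only on $q$}.

Let $A$ be the open dominant alcove of $W$ with $0\in\bar A$. It determines the length function $\ell$. Let ${}^fW$ be the set of $v\in W$ which are shortest in $W_fv$, or equivalently for which $vA$ is dominant.

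The vectors $q_\alpha\alpha^\vee$ form a root system. Let $\Lambda$ be its root lattice, so that $W=W_f\ltimes\Lambda$, and let $\cG$ be the adjoint group with these roots. The form identifies real cocharacters of $\cG$ with vectors of $\sV$. This gives the meaning of $|\hc|$.

\subsection{The Kazhdan--Lusztig basis}
Let $C_v=\sum_wP_{w,v}(1)\,w\in\mathbb Z[W]$, and define integers $n_u(w)$ by $w=\sum_un_u(w)C_u$. The structure constants of the basis $C_v$ are nonnegative. We write $a\geq0$ if all coefficients of $a$ in this basis are nonnegative.

Expand along a reduced word, using $C_{\mathsf s}=1+\mathsf s$ for simple $\mathsf s$, and apply the augmentation. This gives
\[
\sum_wP_{w,v}(1)\leq2^{\ell(v)},\qquad\sum_u|n_u(w)|\leq3^{\ell(w)} .
\]
Let $\cB$ be the Fr\'echet algebra of sums $\sum a_ww$ with $\sum|a_w|R^{\ell(w)}<\infty$ for all $R$. By these bounds, $\cB$ has the same description in the basis $C_v$. Every finite-dimensional representation of $W$ extends continuously to $\cB$.

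The $C_v$ with $v\notin{}^fW$ span the right ideal generated by the $1+\mathsf s$, for $\mathsf s\in W_f$ simple. In particular, $n_u$ is $W_f$-antisymmetric on the left when $u\in{}^fW$.

\subsection{Characters}
For $\lambda\in P$ write $(\lambda+\rho)/\kappa=uy$, with $y\in\bar A$ and $u\in W$ as long as possible. We call $u$ the \emph{label} of $L_\kappa(\lambda)$. If $\lambda$ is dominant, then $u\in{}^fW$. Kashiwara--Tanisaki \cite[Theorem 1.1]{KT} proved that
\begin{equation}\label{e:KT}
\ch L_\kappa(\lambda)=\sum_{w\in W}n_u(w)\,\ch M_\kappa(\kappa\,wy-\rho),
\end{equation}
where $M_\kappa(\cdot)$ denotes a Verma module. Put
\[
G_t(x)=(2\pi t)^{-r/2}e^{-|x|^2/2t},\qquad K_u(t,x,y)=\sum_{w\in W}n_u(w)\,G_t(x-wy).
\]
Let $x$ lie in the open fundamental alcove of $\widehat\fg$, and set $t=1/\beta\kappa$. Completing the square in \eqref{e:KT} gives
\begin{equation}\label{e:char}
\tr_{L_\kappa(\lambda)}e^{-\beta(L_0-x)}=e^{\beta|\kappa x-\rho|^2/2\kappa}\;\Theta(\beta,x)\;(2\pi t)^{r/2}K_u(t,x,y).
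\end{equation}
Here $\Theta=\prod(1-e^{-\beta\hat\alpha(x)})^{-1}>0$, the product being over the positive affine roots with multiplicity, viewed as affine functions on $\sV$.

We will also use the classical estimate, for $m>0$,
\begin{equation}\label{e:gamma}
\prod_{n\geq0}(1-e^{-\beta(m+n)})^{-1}\sim\frac{\Gamma(m)}{\sqrt{2\pi}}\,\beta^{m-1/2}e^{\pi^2/6\beta}.
\end{equation}

\subsection{Reduction}
Let $x_f\in\sV$ be half the dominant neutral element for $f$. We use the conformal vector attached to the grading of $\fg$ by $x_f$. Let $j$ run over the spins of the irreducible $\mathfrak{sl}_2$-summands of $\fg$. There are $\dim\fg^f$ of them, and $\sum(2j+1)=\dim\fg$. By \eqref{e:gamma}, the character of the universal $\cW$-algebra satisfies
\begin{equation}\label{e:Pi}
\Pi_f(\beta)=\prod_j\prod_{n\geq0}(1-e^{-\beta(1+j+n)})^{-1}\sim\text{const}\cdot\beta^{\dim\fg/2}e^{\pi^2\dim\fg^f/6\beta}.
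\end{equation}

For $\lambda$ dominant integral, the reduction of $L_\kappa(\lambda)$ is concentrated in cohomological degree zero, at every level \cite{Ar15}. Its character is therefore given by the Euler--Poincar\'e formula \cite[Section 3]{KRW}, which we state as follows. Let $V_\mu$ be the simple $\fg$-module of highest weight $\mu$, and $\mathbb V_\mu$ the induced Weyl module. If $\ch L_\kappa(\lambda)=\sum m_\mu\ch\mathbb V_\mu$, then
\begin{equation}\label{e:EP}
\tr_{H_f(L_\kappa(\lambda))}e^{-\beta L_0}=\Pi_f(\beta)\sum_\mu m_\mu\,e^{-\beta(|\mu+\rho|^2-|\rho|^2)/2\kappa}\,\tr_{V_\mu}e^{\beta x_f}.
\end{equation}

\subsection{Cells}\label{ss:cells}

\subsubsection{}
We order two-sided cells so that $\{1\}$ is the largest. Thus if $C_v$ occurs in $C_{v_1}C_{v_2}$, then the cell of $v$ is at most those of $v_1$ and $v_2$.

Fix a cell $c$. Let $J_c$ be its complexified asymptotic ring, with basis $\st_z$ for $z\in c$. Define $\iota:\mathbb C[W]\to J_c$ by $\iota(C_z)=\st_z$ for $z\in c$, and $\iota(C_v)=0$ for $v\notin c$. Put $\phi(a)=\iota(a\sum_dC_d)$, where $d$ runs over the distinguished involutions in $c$.

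By \cite[2.4]{Lu87}, $\phi$ is an algebra homomorphism, and
\begin{equation}\label{e:J}
\iota(ab)=\phi(a)\,\iota(b)\qquad\text{for $b$ in the span of the $C_z$, $z\in c$.}
\end{equation}
For each $z\in c$ there is a $d$ with $\st_z\st_d=\st_z$, so that $C_z$ occurs in $C_zC_d$. Hence, coefficientwise,
\begin{equation}\label{e:dom}
0\leq\iota(a)\leq\phi(a)\qquad\text{for }a\geq0 .
\end{equation}

\subsubsection{}
Let $\ce$ correspond to $c$ under Lusztig's bijection \cite[4.8]{Lu89}. Let $F$ be a maximal compact subgroup of the reductive group $Z_{\cG}(\ce,\hc)$. It contains the central element $\sigma=\exp(\pi i\hc)$.

By Bezrukavnikov--Ostrik \cite[Theorem 4]{BO}, there is a finite $F$-set $Y$ of centrally extended points with the following property. The ring $J_c$ is the Grothendieck ring of equivariant vector bundles on $Y\times Y$ under convolution, and the $\st_z$ are the irreducible bundles. A representation $U$ of $F$ defines a central element $[U]\in J_c$, supported on the diagonal.

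For $s\in F$, choose a unitary lift of $s$ at each point of $Y^s$. Let $\pi_s(\st_z)$ be the $Y\times Y$ matrix whose entries on $Y^s\times Y^s$ are the traces of $s$ on the fibers of $\st_z$, and whose other entries are zero. Then $\pi_s$ is a representation of $J_c$ on $\mathbb C^{Y^s}$. Entrywise,
\begin{equation}\label{e:abs}
|\pi_s(\st_z)|\leq\pi_1(\st_z).
\end{equation}
By Schur orthogonality, the coefficient of $\st_z$ in $a\in J_c$ is
\begin{equation}\label{e:inv}
a_z=\int_F\tr\big(\pi_s(a)\,\pi_s(\st_z)^*\big)\,ds .
\end{equation}

Complete $J_c$ for the $\ell^1$ norm in which $\|\st_z\|$ is the sum of the entries of $\pi_1(\st_z)$. The maps $\phi$ and $\iota$ extend continuously from $\cB$ to this completion, and \eqref{e:J}--\eqref{e:inv} remain valid.

\subsubsection{}
For a representation $U$ of $\cG$, the element $z_U=\sum_{\mu\in\Lambda}\dim U_\mu\cdot\mu$ is central in $\mathbb C[W]$. It is the class of Gaitsgory's central sheaf. By \cite[Theorems 1 and 2]{BO}, that sheaf acts on the cell through the restriction of $U$ to $F$. Hence
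\begin{equation}\label{e:cc}
\phi(z_U)=\sum_i(-1)^i[U_i],\qquad\text{so that}\qquad\pi_s\phi(z_U)=\tr(\sigma s,U)\ \text{ on }\mathbb C^{Y^s}.
\end{equation}
Here $U_i$ is the $i$-eigenspace of $\hc$. The signs appear because a simple perverse sheaf has class $(-1)^{\ell(z)}C_z$, and because the weight filtration is the monodromy filtration.

\subsubsection{}\label{sss:modes}
Let $M$ be a finite-dimensional $W$-module. Call $\xi\in\sV$ a \emph{mode} of $M$ if the generalized eigenspace of $\Lambda$ for the character $e^{2\pi i(\xi|\cdot)}$ contains a nonzero vector fixed by the stabilizer of $\xi$ in $W_f$. The set of modes depends only on the composition factors of $M$.

Let $\mathfrak n_\xi\subset\operatorname{Lie}\cG$ be the sum of the eigenspaces of $\xi$ with positive integer eigenvalues.

\begin{pro}\label{p:springer}
A vector $\xi$ is a mode of $\phi^*M$ for some simple $J_c$-module $M$ if and only if the orbit of $\ce$ meets $\mathfrak n_\xi$.
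\end{pro}

\begin{proof}
This combines three known results.

First, in the Grothendieck group, the modules $\phi^*M$ are the standard modules attached to $\ce$. These are the nonzero multiplicity spaces for $\pi_0Z_{\cG}(s,\ce)$ in the cohomology of the variety of Borel subalgebras which contain $\ce$ and are fixed by $s$, for $s$ semisimple and centralizing $\ce$. See \cite[4.2, 4.8]{Lu89}, or \cite[Theorem C]{BKK} and the discussion following it. In our normalization the Springer action is twisted by the sign character, since every $C_{\mathsf s}$ acts by zero for the cell $\{1\}$.

Second, take $s=\exp(2\pi i\xi)$ and $H=Z_{\cG}(s)^\circ$. By \cite{Ka}, the generalized eigenspace of $\Lambda$ for $s$ is, as a module for the Weyl group of $H$, a sum of the cohomologies of Springer fibers of $H$. They lie over the conjugates of $\ce$ under $Z_{\cG}(s)$.

Third, the stabilizer of $\xi$ in $W_f$ is the Weyl group of a parabolic subgroup of $H$ with nilradical $\mathfrak n_\xi$. By \cite{BM}, its sign character occurs in the cohomology of the Springer fiber over $e'$ exactly when $e'\in H\cdot\mathfrak n_\xi$.
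\end{proof}

Finally, the Dynkin cocharacter is optimal for $\ce$ in the sense of Kempf \cite{Ke,Sl}. That is,
\begin{equation}\label{e:kempf}
\text{if a conjugate of $\ce$ is a sum of eigenvectors of $\xi$ with eigenvalues $\geq1$, then }|\xi|\geq|\hc/2| .
\end{equation}

\section{Growth of reductions}

\subsection{Overview of the argument}
The functions $K_u$ are the coefficients of a heat kernel $\bK_t$ with values in $\cB$. In Section \ref{ss:heat} we show that $\bK_t\geq0$. The core of the paper is Theorem \ref{t:heat}, which gives the long time behavior of every nonnegative solution of this heat equation.

To prove it, we apply the representations $\pi_s\phi$. At $s=1$ we get a positive semigroup. Its leading eigenvalue produces the growth, and we compute it in Section \ref{ss:bottom}. Integrating over $s$ near $1$ produces the weight. The cells above $c$ feed into $c$, and a strict Perron--Frobenius inequality shows that their contribution decays faster.

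In Section \ref{ss:proof} we show that reduction yields a nonnegative solution, by translating the level. Section \ref{ss:vac} treats the vacuum.

\subsection{The heat kernel}\label{ss:heat}
For $x,y\in\sV$ and $t>0$, put
\[
\bK_t(x,y)=\sum_{w\in W}G_t(x-wy)\,w=\sum_{u\in W}K_u(t,x,y)\,C_u\ \in\ \cB .
\]
The anti-involution $w\mapsto w^{-1}$ sends $\bK_t(x,y)$ to $\bK_t(y,x)$. The alcoves $wA$ tile $\sV$ and $G_t*G_{t'}=G_{t+t'}$, so
\begin{equation}\label{e:semi}
\bK_{t+t'}(x,y)=\int_A\bK_t(x,z)\,\bK_{t'}(z,y)\,dz .
\end{equation}
For a continuous map $\bff:\bar A\to\cB$, write $(\bK_t*\bff)(x)=\int_A\bK_t(x,z)\bff(z)\,dz$.

\begin{lem}\label{l:pos}
Each $K_v(t,\cdot,\cdot)$ is nonnegative on $\bar A\times\bar A$, and positive almost everywhere.
\end{lem}

\begin{proof}
After rescaling $\sV$, which only rescales $t$, the pair $(W,A)$ is the Weyl group and fundamental alcove of an untwisted affine Lie algebra $\widehat\fg'$. Here $\fg'$ is $\fg$ or its Langlands dual.

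Let $y\in A$ be rational. Choose a positive integer $\kappa'$ such that $\kappa'y$ is a weight of $\fg'$. Every $v\in W$ is then the label of a simple $\widehat\fg'$-module, with highest weight $\kappa'vy-\rho'$. By \eqref{e:char} for $\widehat\fg'$, we have $K_v(t,x,y)>0$ for all $x\in A$ and $t>0$. Such $y$ are dense, and $K_v$ is real analytic.
\end{proof}

\begin{theo}\label{t:heat}
Let $\bff:\bar A\to\cB$ be continuous with $\bff\geq0$. Let $u\in c$ and $x\in\bar A$, and let $k_u(t,x)$ be the coefficient of $C_u$ in $(\bK_t*\bff)(x)$. Then either $k_u(t,x)=0$ for all $t$, or there is $a>0$ with
\[
k_u(t,x)\sim a\;t^{-\dim F/2}\exp\Big(-\frac{\pi^2|\hc|^2}{2}\,t\Big)\qquad\text{as }t\to\infty .
\]
\end{theo}

The proof occupies the next three subsections.

\subsection{Perron--Frobenius estimates}

\subsubsection{}
For $s\in F$, let $T^s_t$ be the integral operator on $C(\bar A,\mathbb C^Y)$ with kernel $\pi_s\phi(\bK_t(x,z))$. It acts on matrix-valued functions column by column. We write $T_t=T_t^1$. Inequalities between operators refer to the entries of their kernels.

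These operators are compact, and have the same nonzero spectrum on $L^2$. By \eqref{e:semi} they form a semigroup in $t$. By Lemma \ref{l:pos} and \eqref{e:abs},
\begin{equation}\label{e:Ts}
|T^s_t|\leq T_t .
\end{equation}

Every pair $(i,j)\in Y\times Y$ lies in the support of some $\st_z$. So by Lemma \ref{l:pos} and \eqref{e:dom}, every entry of the kernel of $T_t$ is positive almost everywhere.

Jentzsch's theorem \cite[V.6]{Sch} now applies. The spectral radius $e^{-E}$ of $T_1$ is an algebraically simple eigenvalue, and all other eigenvalues have smaller modulus. The spectral projector is $g\mapsto\varphi\,\langle\psi,g\rangle$, where $\varphi$ and $\psi$ are continuous, nonnegative, and have all components positive almost everywhere. It follows that $T_t\varphi=e^{-Et}\varphi$, and that $\|T_t\|=O(e^{-Et})$ for $t\geq1$.

\begin{lem}\label{l:strict}
Let $T'$ have a continuous kernel with $0\leq T'\leq T_1$. Suppose the diagonal entries of the kernel of $T_1-T'$ are positive almost everywhere. Then the spectral radius of $T'$ is less than $e^{-E}$.
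\end{lem}

\begin{proof}
Suppose the spectral radius $\varrho$ is nonzero. By the Krein--Rutman theorem, $T'g=\varrho g$ for some nonzero $g\geq0$. Then $(e^{-E}-\varrho)\langle\psi,g\rangle=\langle\psi,(T_1-T')g\rangle>0$.
\end{proof}

\subsubsection{}
For $a\in\cB$, let $a^>$ be the part of $a$ supported on the cells strictly above $c$. Put $\bk_t=\bK_t*\bff$.

\begin{lem}\label{l:higher}
There is $\epsilon>0$ such that $\|\pi_1\phi(\bk_t^>)\|=O(e^{-(E+\epsilon)t})$ for $t\geq1$.
\end{lem}

\begin{proof}
Let $T'$ have kernel $\pi_1\phi(\bK_1^>)$. By \eqref{e:dom}, the kernel of $T_1-T'$ is at least $\pi_1\iota(\bK_1)$. So Lemma \ref{l:strict} applies to $T'$.

A product $C_{v_1}C_{v_2}$ has a term above $c$ only if both factors lie above $c$. By positivity, $\bk^>_{t+1}\leq\bK_1^>*\bk_t^>$. Iterating, $\pi_1\phi(\bk^>_{t+n})\leq(T')^n\pi_1\phi(\bk_t)$ for $t\in[1,2]$ and all $n\geq0$.
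\end{proof}

\begin{lem}\label{l:away}
For each neighborhood $\Omega$ of $1$ in $F$, there is $\epsilon'>0$ such that $\|T^s_t\|=O(e^{-(E+\epsilon')t})$, uniformly for $s\notin\Omega$ and $t\geq1$.
\end{lem}

\begin{proof}
Let $U$ be the sum of the trivial representation of $F$ and a faithful one. There is $\delta>0$ with $|\tr(s,U)|\leq\dim U-\delta$ for $s\notin\Omega$.

The element $[U]$ involves finitely many $\st_z$. By Lemma \ref{l:pos} and \eqref{e:dom}, there is a continuous function $\eta\geq0$ on $\bar A\times\bar A$, positive almost everywhere, with $\phi(\bK_1)\geq\eta\,[U]$. Applying \eqref{e:abs} to $\phi(\bK_1)-\eta[U]$ gives
\[
|\pi_s\phi(\bK_1)|\leq\pi_1\phi(\bK_1)-\delta\,\eta\cdot\mathrm{Id}\qquad\text{for }s\notin\Omega .
\]
The right side is the kernel of an operator $T'$, independent of $s$, to which Lemma \ref{l:strict} applies. Finally, $|T^s_{t+n}|\leq(T')^nT_t$ for $t\in[1,2]$.
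\end{proof}

\subsection{The bottom of the spectrum}\label{ss:bottom}

\begin{lem}\label{l:fourier}
The nonzero eigenvalues of $T^s_t$ are the numbers $e^{-2\pi^2|\xi|^2t}$, for $\xi$ a mode of $\pi_s\phi$.
\end{lem}

\begin{proof}
The operator $\bK_t*$ acts on $L^2(A,M)$ for any finite-dimensional $W$-module $M$, and is block triangular with respect to a composition series. So we may replace $\pi_s\phi$ by a composition factor $M$. The lattice $\Lambda$ acts semisimply on $M$, and by \eqref{e:cc} its eigenvalues have modulus one.

Extend $g\in L^2(A,M)$ to $\sV$ by $g(wz)=w\,g(z)$. Then $\bK_t*g$ is the ordinary convolution $G_t*g$. Such functions $g$ are the Fourier series $\sum_\xi e^{2\pi i(\xi|\cdot)}m_\xi$ in which $\Lambda$ acts on $m_\xi$ by $e^{2\pi i(\xi|\cdot)}$, and $m_{w\xi}=w\,m_\xi$ for $w\in W_f$. Thus $m_\xi$ can be nonzero exactly when $\xi$ is a mode. Convolution with $G_t$ multiplies the term indexed by $\xi$ by $e^{-2\pi^2|\xi|^2t}$.
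\end{proof}

\begin{pro}\label{p:E}
We have $E=\pi^2|\hc|^2/2$.
\end{pro}

\begin{proof}
By Proposition \ref{p:springer} and \eqref{e:kempf}, every mode of $\pi_1\phi$ has length at least $|\hc/2|$. So $E\geq\pi^2|\hc|^2/2$ by Lemma \ref{l:fourier}.

Conversely, $\ce\in\mathfrak n_{\hc/2}$. So $\hc/2$ is a mode of $\phi^*M$ for some simple $J_c$-module $M$. By Lemma \ref{l:fourier} and \eqref{e:Ts}, it suffices to show that $M$ is a composition factor of $\pi_{s_0}$ for some $s_0\in F$.

The central elements $[U]$ act on $M$ by $\tr(s_0,U)$, for some semisimple $s_0$ in the complexification of $F$. By \eqref{e:cc}, $\sigma s_0$ is conjugate in $\cG$ to $\exp(\pi i\hc)$. So $s_0$ has finite order, and we may take $s_0\in F$.

For $a\in J_c$, each function $s\mapsto\tr\pi_s(a^n)$ is a linear combination of characters of $F$. By Newton's identities, so is each coefficient of $\chi_a(X)=\det(X-\pi_s(a))$. We may thus regard $\chi_a$ as having central coefficients in $J_c$. Then $\chi_a(a)=0$, by the Cayley--Hamilton theorem and \eqref{e:inv}.

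If $\pi_{s_0}(a)=0$, this identity says that $a^{|Y|}$ kills $M$. So $\ker\pi_{s_0}$ acts on the simple module $M$ as a nil ideal, hence by zero. Therefore $M$ is a composition factor of $\pi_{s_0}$.
\end{proof}

\subsubsection{}
The identity component of $F$ fixes $Y$. For $s$ near $1$ we choose the lifts of $s$ analytically, so that $T^s_1$ is an analytic family.

By perturbation theory there are a compact neighborhood $\Omega$ of $1$ and an $\epsilon>0$ with the following properties. For $s\in\Omega$, the operator $T_1^s$ has a simple eigenvalue $e^{-E(s)}$ and a rank one spectral projector $P_s$, both analytic in $s$, with $E(1)=E$. Uniformly on $\Omega$,
\begin{equation}\label{e:gap}
\|T^s_t(1-P_s)\|=O(e^{-(E+\epsilon)t})\qquad\text{for }t\geq1 .
\end{equation}
By Lemma \ref{l:fourier}, $E(s)$ is real and $T^s_tP_s=e^{-E(s)t}P_s$. By \eqref{e:Ts}, $E(s)\geq E$. We take $\epsilon$ small enough for Lemma \ref{l:higher}, and shrink $\Omega$ so that $E(s)\leq E+\epsilon/2$.

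\begin{lem}\label{l:hess}
In exponential coordinates near $1$, the function $E(s)-E$ is a positive definite quadratic form on $\operatorname{Lie}F$.
\end{lem}

\begin{proof}
The function is invariant under conjugation, so we may restrict to a maximal torus of $F$. This torus commutes with $\hc$. So we may write its elements as $s=\exp(2\pi iX)$, with $X$ in a subspace of $\sV$, and take $\hc\in\sV$.

By \eqref{e:cc}, each mode of $\pi_s\phi$ is $W_f$-conjugate to a vector $\xi_0+X$, with $\xi_0\in\hc/2+\Lambda^*$ and $\Lambda^*$ the dual lattice. So for each small $X$, the number $E(s)$ is the value of one of finitely many polynomials $2\pi^2|\xi_0+X|^2$. Being analytic, $E(s)$ coincides with one of them near $0$. It has a minimum at $X=0$, so the linear term vanishes. Hence $E(s)=E+2\pi^2|X|^2$.
\end{proof}

\subsection{Long time asymptotics}\label{ss:long}

\begin{proof}[Proof of Theorem \ref{t:heat}]
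Put $g^s_t=\pi_s\iota(\bk_t)$, a matrix-valued function on $\bar A$. By \eqref{e:dom} and \eqref{e:abs},
\[
|g^s_t|\leq\pi_1\phi(\bk_t)=T_t\,\pi_1\phi(\bff),
\]
so $\|g^s_t\|=O(e^{-Et})$ for $t\geq1$.

\emph{Step 1: a renewal equation.} We have $\bk_{t+t'}=\bK_t*\bk_{t'}$. Only the terms of $\bk_{t'}$ in $c$ or above $c$ contribute to the terms of this product in $c$. So by \eqref{e:J},
\begin{equation}\label{e:ren}
g^s_{t+t'}=T^s_t\,g^s_{t'}+R^s_{t,t'},\qquad R^s_{t,t'}=\pi_s\iota(\bK_t*\bk^>_{t'}).
\end{equation}
We have $|R^s_{t,t'}|\leq R^1_{t,t'}\leq T_t\,\pi_1\phi(\bk_{t'}^>)$. By Lemma \ref{l:higher}, uniformly in $s$,
\begin{equation}\label{e:R}
\|R^s_{t,t'}\|=O(e^{-Et-(E+\epsilon)t'})\qquad\text{for }t,t'\geq1 .
\end{equation}

\emph{Step 2: negligible terms.} Apply \eqref{e:ren} with both times equal to $t/2$, and use \eqref{e:R}, Lemma \ref{l:away} and \eqref{e:gap}. We find $\epsilon''>0$ such that $g^s_t$ for $s\notin\Omega$, and $(1-P_s)g^s_t$ for $s\in\Omega$, are uniformly $O(e^{-(E+\epsilon'')t})$.

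\emph{Step 3: the main term.} For $s\in\Omega$ put $b_t(s)=e^{E(s)t}P_s\,g^s_t$. By \eqref{e:ren},
\begin{equation}\label{e:b}
b_{t+t'}(s)-b_{t'}(s)=e^{E(s)(t+t')}P_s\,R^s_{t,t'} .
\end{equation}
For $t\in[1,2]$ this is $O(e^{-\epsilon t'/2})$, by \eqref{e:R}. So $b_t(s)$ converges uniformly on $\Omega$ to a continuous limit $b(s)$. By \eqref{e:inv} and Step 2,
\[
k_u(t,x)=\int_\Omega e^{-E(s)t}\tr\big(b_t(s)(x)\,\pi_s(\st_u)^*\big)\,ds+O(e^{-(E+\epsilon'')t}).
\]
By Lemma \ref{l:hess} and Laplace's method, $t^{\dim F/2}e^{Et}k_u(t,x)$ converges to a positive multiple of
\begin{equation}\label{e:const}
\sum_{i,j\in Y}b(1)(x)_{ij}\;\pi_1(\st_u)_{ij}.
\end{equation}

\emph{Step 4: positivity of the limit.} The projector $P_1$ is positive and $R^1_{t,t'}\geq0$. So \eqref{e:b} shows that $b(1)\geq b_{t_0}(1)\geq0$ for every $t_0>0$.

Suppose $k_u(t_0,x)>0$, and choose $(i,j)$ with $\pi_1(\st_u)_{ij}>0$. Then $g^1_{t_0}(x)_{ij}>0$. By continuity, the $j$-th column of $g^1_{t_0}$ has positive pairing with $\psi$.

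We claim that $\varphi_i(x)>0$. Otherwise, the equation $T_{t_0}\varphi=e^{-Et_0}\varphi$ forces the $i$-th row of the kernel $T_{t_0}(x,\cdot)$ to vanish. Then the $i$-th row of $(T_{t_0}\pi_1\phi(\bff))(x)$ vanishes. But this matrix dominates $g^1_{t_0}(x)$, a contradiction.

Hence $b_{t_0}(1)(x)_{ij}>0$, and \eqref{e:const} is positive. Proposition \ref{p:E} completes the proof.
\end{proof}

\subsection{Translating the level}\label{ss:proof}

\subsubsection{}
For a smooth function on $\sV$, let $\cD$ be the value at $x_f$ of its derivative $\prod\partial_\alpha$, the product being over the positive roots orthogonal to $x_f$. Put $\varpi(x)=\prod_{\alpha>0}(\alpha|x)$. Then $\cD\varpi>0$, and $\cD(\varpi g)=\cD\varpi\cdot g(x_f)$ for every smooth $g$. Below, $\cD$ acts in the first space variable of $K_u$.

\begin{lem}\label{l:red}
Let $\lambda$ be dominant integral, with $(\lambda+\rho)/\kappa=uy$ and label $u$. Then
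\[
\tr_{H_f(L_\kappa(\lambda))}e^{-\beta L_0}=\gamma(\beta)\;\cD K_u(1/\beta\kappa,\,\cdot\,,y),
\]
where $\gamma(\beta)>0$ and $\gamma(\beta)\sim\mathrm{const}\cdot e^{\pi^2\dim\fg^f/6\beta}$ as $\beta\downarrow0$.
\end{lem}

\begin{proof}
By \eqref{e:KT} and the antisymmetry of $n_u$, the coefficient $m_\mu$ in \eqref{e:EP} is the sum of $n_u(w)$ over the $w$ with $\kappa\,wy=\mu+\rho$. Replace $x_f$ in \eqref{e:EP} by a variable $x$, and put $t=1/\beta\kappa$. By Weyl's character formula, the sum over $\mu$ becomes
\[
e^{\beta|\rho|^2/2\kappa+\beta\kappa|x|^2/2}\;\frac{(2\pi t)^{r/2}K_u(t,x,y)}{\prod_{\alpha>0}2\sinh(\beta(\alpha|x)/2)} .
\]
The function $K_u$ is antisymmetric in $x$, so $K_u/\varpi$ is smooth. Its value at $x_f$ is $\cD K_u/\cD\varpi$. The remaining factor is positive at $x_f$, and is asymptotic to a constant times $\beta^{-\dim\fg/2}$. Now multiply by $\Pi_f$ and use \eqref{e:Pi}.
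\end{proof}

\begin{lem}\label{l:redpos}
For every $v\in{}^fW$, $z\in\bar A$ and $t>0$, we have $\cD K_v(t,\cdot,z)\geq0$.
\end{lem}

\begin{proof}
Replace $\kappa$ by $\kappa'=\kappa+N$, for a positive integer $N$. This does not change $W$, $A$, $K_v$ or $\cD$.

If $z\in A\cap\kappa'^{-1}P$, then $\lambda'=\kappa'vz-\rho$ is dominant integral, and $L_{\kappa'}(\lambda')$ has label $v$. By Lemma \ref{l:red} at this level, $\cD K_v(t,\cdot,z)$ is a positive multiple of the trace of $e^{-\beta L_0}$ on $H_f(L_{\kappa'}(\lambda'))$, with $\beta=1/t\kappa'$. So it is nonnegative. As $N$ varies, these points $z$ are dense in $\bar A$.
\end{proof}

\begin{proof}[Proof of the formulas in Theorem \ref{t:main}]
Put
\[
\bff(z)=\sum_{v\in{}^fW}\cD K_v(1,\cdot,z)\,C_v .
\]
This is a continuous map $\bar A\to\cB$, and $\bff\geq0$ by Lemma \ref{l:redpos}.

Apply $\cD$ to \eqref{e:semi}. The $C_v$ with $v\notin{}^fW$ span a right ideal, and $u\in{}^fW$. So $\cD K_u(t+1,\cdot,y)$ is the coefficient of $C_u$ in $\int_A\bff(z)\bK_t(z,y)\,dz$.

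Let $\bff^\flat$ be the image of $\bff$ under $w\mapsto w^{-1}$. The same number is then the coefficient of $C_{u^{-1}}$ in $(\bK_t*\bff^\flat)(y)$. The elements $u$ and $u^{-1}$ lie in the same two-sided cell. If $H_f(L_\kappa(\lambda))\neq0$, this coefficient is positive by Lemma \ref{l:red}. So Theorem \ref{t:heat} gives
\[
\cD K_u(t,\cdot,y)\sim a\,t^{-\dim F/2}e^{-\pi^2|\hc|^2t/2},\qquad a>0 .
\]
Substitute $t=1/\beta\kappa$ in Lemma \ref{l:red}, and note that $\dim_{\mathbb R}F=\dim_{\mathbb C}Z_{\cG}(\ce,\hc)$.
\end{proof}

\subsection{The vacuum}\label{ss:vac}

It remains to identify the cell when $\lambda=0$. The argument is a combinatorial form of Ostrik's comparison of cells with tensor ideals of tilting modules \cite{Os}.

\begin{pro}
Let $u$ be the label of $L_\kappa(0)$, so that $uy=\rho/\kappa$. Let $w_y$ be the longest element of the stabilizer $W_y$. Then $u$ and $w_y$ lie in the same two-sided cell.
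\end{pro}

\begin{proof}
Since $u$ is longest in $uW_y$, its cell is at most that of $w_y$. For the converse, let $I\subset\mathbb Q[W]$ be the ideal spanned by the $C_v$ whose cell is at most that of $u$.

Let $M=\mathbb Q[\kappa^{-1}P]$, with basis $[x]$ and the affine action of $W$. Multiplication by the subring $M^{W_f}$ commutes with $W$. Put $\alt=\sum_{w\in W_f}(-1)^{\ell(w)}w$. The $M^{W_f}$-module $\alt M$ is generated by $\alt[\rho/\kappa]$.

We claim that if $w<u$ and $wy\neq uy$, then $|wy|<|uy|$. Descend from $u$ to $w$ by reflections, each in a wall separating the current alcove from $A$. No step increases the distance from the image of $y$ to $0$. Consider the first step that moves the image of $y$. It starts from an alcove whose closure contains $\rho/\kappa$, so this alcove is dominant. The wall therefore misses $0$, and the distance drops strictly. This proves the claim.

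A weight shorter than $\rho$ is singular, and so is killed by $\alt$. Hence $\alt C_u[y]=|W_y|\alt[\rho/\kappa]$. It follows that $\alt(IM)=\alt M$.

By \cite{LX}, the two-sided cell of $w_y$ meets ${}^fW$ in a right cell. This right cell meets the left cell of $w_y$ \cite[2.4]{BO}, say in $v$. Then $v\in{}^fW$, and $v$ is longest in $vW_y$.

Projecting onto the span of the orbit $Wy$, we get $\alt C_v[y]=\alt a[y]$ for some $a\in I$. This span is isomorphic to $\mathbb Q[W]C_{w_y}$, so
\[
\alt\big(|W_y|\,C_v-aC_{w_y}\big)=0 .
\]
The kernel of left multiplication by $\alt$ is spanned by the $C_{v'}$ with $v'\notin{}^fW$. So $C_v$ occurs in $aC_{w_y}\in I$, as required.
\end{proof}

This completes the proof of Theorem \ref{t:main}.

\begin{proof}[Proof of Corollary \ref{c:A}]
Here $\cG=PGL_n$, with roots $q\alpha$. The point $\rho/\kappa$ lies on a wall in the direction $\alpha$ exactly when $p$ divides the height of $\alpha$. So $W_y\cong S_{m+1}^{\,b}\times S_m^{\,p-b}$.

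In type $A$, the cell of $w_y$ corresponds to the transposed partition \cite{Lu85}. Thus $\ce$ has Jordan type $(p^m,b)$. A Jordan block of size $j$ contributes $(j^3-j)/3q^2$ to $|\hc|^2$. The reductive centralizer is $(GL_m\times GL_1)/\mathbb G_m$ if $b>0$, and $PGL_m$ if $b=0$.
\end{proof}

\begin{example}
Take $\fg=\mathfrak{so}_8$ and $k=-2$, so $\kappa=4$. Exactly one positive root has height divisible by $4$. So $\ce$ is subregular, and $|\hc/2|^2=6$. Theorem \ref{t:main} gives $\mathbf w=0$ and $\mathbf g=\dim\fg^f-18$.

For $f=0$ we get $\mathbf g=10$, in agreement with the character $E_4'/\eta^{10}$ found, up to a scalar, in \cite{AK}. For $f$ minimal we get $\mathbf g=0$, in agreement with the known fact that this $\cW$-algebra is one-dimensional.
\end{example}

\appendix

\section{Arbitrary highest weights}\label{a:gen}

\subsection{Integral Weyl groups}
Let $\kappa\in\mathbb Q_{>0}$, and let $\lambda$ be any complex weight. Let $W_\lambda$ be generated by the reflections in the real affine roots that are integral for $\lambda$. Let $\sV_\lambda\subset\sV$ be the span of their finite parts.

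Since $\kappa$ is rational, the set of integral roots is periodic. So $W_\lambda$ acts on $\sV_\lambda$ as a product of irreducible affine Weyl groups. Let $A$ be its alcove containing the projection of the fundamental alcove of $\widehat\fg$. Write the projection of $(\lambda+\rho)/\kappa$ to $\sV_\lambda$ as $uy$, with $y\in\bar A$ and $u$ as long as possible. Formula \eqref{e:KT} holds for $W_\lambda$ \cite{KT}, with the component of $\lambda+\rho$ orthogonal to $\sV_\lambda$ held fixed.

In each irreducible factor, the cell of $u$ gives a neutral element $\hc_i$ and a compact group $F_i$. Put
\[
\mathbf w_\lambda=r-\dim\sV_\lambda+\sum_i\dim F_i,\qquad\mathbf d_\lambda=\frac3\kappa\sum_i|\hc_i|^2 .
\]

\subsection{Principal $\cW$-algebras}
We recall Arakawa's theorem \cite[Sections 7.6 and 7.7]{Ar07}. At noncritical level, every simple highest weight module over the principal $\cW$-algebra is the ``minus'' reduction $\mathbf L(\lambda)$ of $L_\kappa(\lambda)$, for an antidominant $\lambda$. Up to a power of $e^{-\beta}$, its character is obtained from the Verma expansion of $\ch L_\kappa(\lambda)$ by the substitution
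\begin{equation}\label{e:sub}
\ch M_\kappa(\mu)\mapsto e^{-\beta(\mu+\rho|\mu+\rho)/2\kappa}\prod_{n\geq1}(1-e^{-\beta n})^{-r}.
\end{equation}

\begin{theo}\label{t:gen}
Let $\kappa\in\mathbb Q_{>0}$.
\begin{enumerate}
\item For $x$ in the open fundamental alcove, the module $L_\kappa(\lambda)$, graded by $L_0-x$, has weight $\mathbf w_\lambda$ and growth $\dim\fg-\mathbf d_\lambda$.
\item For $\lambda$ antidominant, $\mathbf L(\lambda)$ has weight $\mathbf w_\lambda$ and growth $r-\mathbf d_\lambda$.
\end{enumerate}
\end{theo}

\begin{proof}
Take $x=0$ in case (2). In both cases $x$ projects to a point of $\bar A$. Complete the square as in \eqref{e:char}, with $t=1/\beta\kappa$. The character is the product of four terms.

The first has the form $e^{\mathrm{const}\cdot\beta}$, and tends to $1$. It absorbs the directions orthogonal to $\sV_\lambda$.

The second is $\Theta(\beta,x)$ in case (1), and $\prod(1-e^{-\beta n})^{-r}$ in case (2). By \eqref{e:gamma}, it has weight $r$, and growth $\dim\fg$ or $r$ respectively.

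The third is $(2\pi t)^{\dim\sV_\lambda/2}$.

The fourth is the product of the functions $K_{u_i}(t,x_i,y_i)$ over the irreducible factors. None of them vanishes, since the module is nonzero. Every irreducible affine Weyl group is similar to one of the groups $W$ of Section \ref{s:prelim}. So Theorem \ref{t:heat} applies to each factor, with $\bff=\bK_1(\cdot,y_i)$. Multiplying the four terms gives the result.
\end{proof}

\subsection{Modular invariance}

\begin{cor}
Let $\fg=\mathfrak{sl}_n$ and $\kappa\neq0$. The character of $\mathbf L(\lambda)$, multiplied by a suitable power of $e^{2\pi i\tau}$, is a modular function for a finite index subgroup of $SL_2(\mathbb Z)$ if and only if $\mathbf L(\lambda)$ belongs to the minimal series of \cite{FKW}.
\end{cor}

\begin{proof}
The minimal series characters are modular functions \cite{FKW}. Conversely, the expansion of a nonzero modular function at the cusp $0$ shows that it is asymptotic to a constant times $e^{C/\beta}$, with no power of $\beta$.

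If $\kappa\notin\mathbb Q_{>0}$, the Verma expansion of $\ch L_\kappa(\lambda)$ is finite \cite{KT}. By \eqref{e:sub} and \eqref{e:gamma}, the asymptotics then contain $\beta$ to a power at least $r/2$. So $\kappa\in\mathbb Q_{>0}$, and $\mathbf w_\lambda=0$ by Theorem \ref{t:gen}.

Hence $\sV_\lambda=\sV$. The only reflection subgroup of $S_n$ of full rank is $S_n$, so $W_\lambda$ has type $\widetilde A_{n-1}$. A nilpotent element with finite reductive centralizer in $PGL_n$ is regular, and its cell is $\{1\}$. So $u=1$, which means that $\lambda$ is admissible.

Finally, $K_1(t,x,y)$ vanishes when $x$ lies on a wall. Since the character is nonzero, $0$ lies on no wall of $W_\lambda$. So $\lambda$ is nondegenerate. The modules $\mathbf L(\lambda)$ with $\lambda$ nondegenerate admissible are the minimal series.
\end{proof}

\end{document}
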